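\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\def\p{\partial}
\def\a{\alpha}
\def\b{\beta}
\def\e{\varepsilon}
\def\l{\lambda}
\def\CC{\mathbb C}
\def\K{{\cal K}}
\def\tr{{\rm tr}\,}

\begin{document}
\title{The infinite Calogero--Moser system\\ and entire tau-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider entire functions whose zeros have bounded density and move equicontinuously. No periodicity is assumed. We prove that the zeros satisfy the {\it infinite Calogero--Moser equations} if and only if the function extends, up to a Gaussian factor, to a tau-function of the KP hierarchy which is entire in all the times, and if and only if it is a limit of theta-functions of Jacobians. In particular, the motion exists for all complex times.
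\end{abstract}

\section{Introduction}

It has been known since the work of Airault, McKean and Moser (\cite{amm}) that the poles of solutions of soliton equations move as interacting particles. Krichever identified the rational and the elliptic solutions of the Kadomtsev--Petviashvili (KP) equation with the Calogero--Moser systems (\cite{kr78,kr80}). This correspondence was extended to the whole KP hierarchy in \cite{sh94,pz}, and to colliding particles by Wilson (\cite{w}). In all these cases the number of particles modulo periods is finite.

For a function $\tau(x,y)$ which is entire in $x$, Krichever (\cite{kr}) introduced the equation
\begin{equation}\label{rr}
{\rm res}_x\left(\p_y^2\ln\tau+2(\p_x^2\ln\tau)^2\right)=0 .
\end{equation}
If the order of $\tau$ in $x$ is less than three, then Hadamard's theorem gives $\p_x^3\ln\tau=2\sum_j(x-x_j)^{-3}$, where $x_j(y)$ are the zeros. At a simple zero equation (\ref{rr}) then takes the form
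\begin{equation}\label{cm}
\ddot x_i=-8\sum_{j\ne i}\frac1{(x_i-x_j)^3}\,.
\end{equation}
The main result of \cite{kr} strengthens Shiota's solution (\cite{sh86}) of the Riemann--Schottky problem:

{\it The Jacobians are those indecomposable principally polarized abelian varieties for which the functions $\theta(Ux+Vy+Z)$ satisfy (\ref{rr}) for some vectors $U\neq0$, $V$.}

In the same paper Krichever asked whether equation (\ref{rr}) has a general theory. In his survey \cite{icm} the system (\ref{cm}) is still described as formal, and sections of line bundles on abelian varieties (\cite{ks}) are named as the most general case in which it is known to be more than that. The goal of this paper is to construct such a theory for arbitrary configurations of bounded density.

Let $\tau$ be holomorphic on $\CC\times\Delta$, where $\Delta$ is a disc centered at $0$. We say that $\tau$ is {\it of bounded type} if:

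(B1) for each $y$ the function $\tau(\cdot,y)$ is not identically zero and has order less than three;

(B2) each unit disc contains at most $N$ zeros of $\tau(\cdot,0)$, counted with multiplicity, where $N$ does not depend on the disc;

(B3) for each $\eta>0$ there is $\delta>0$ such that for $|y|<\delta$ every zero of $\tau(\cdot,y)$ is within $\eta$ of a zero of $\tau(\cdot,0)$.

\noindent For example, if $\theta$ is a theta-function of any polarization and $\theta(Ux+Z)\not\equiv0$, then $\theta(Ux+Vy+Z)$ is of bounded type. This follows from the compactness of the closure of $Z+\CC U$ in the abelian variety.

By an {\it entire tau-function} we mean a nonzero function $T$ of finite sequences $t=(t_1,t_2,\ldots)$ which is entire on each space $\CC^n=\{t_j=0,\ j>n\}$ and satisfies all the Hirota equations of the KP hierarchy. It has {\it order at most two} if its restriction to each $\CC^n$ does. We write $T(x,y)$ for $T(x,y,0,\ldots)$. By a {\it Jacobian function} we mean $e^{Q(x,y)}\theta(Ux+Vy+Z)$, where $\theta$ is the Riemann theta-function of a smooth curve, $U,V$ are the vectors of the first two KP flows at a marked point, and $Q$ is a polynomial of degree at most two.

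\begin{theo}\label{t1}
Let $\tau$ be a function of bounded type whose divisor has no multiple components. The following conditions are equivalent.

(a) Equation (\ref{cm}) holds at every simple zero.

(b) There are an entire tau-function $T$ of order at most two and functions $a,b,c$ holomorphic in $\Delta$ such that
\begin{equation}\label{ga}
\tau(x,y)=e^{a(y)x^2+b(y)x+c(y)}\,T(x,y).
\end{equation}

(c) Up to a factor of the same form, $\tau$ is a locally uniform limit of Jacobian functions.

\noindent If they hold, then $T(x,y_1+y)$ is of bounded type for every $y_1\in\CC$.
\end{theo}

Thus a solution which is given for a short time continues through all collisions to all complex times, and its density stays bounded at each moment. Condition (B3) cannot be omitted. The zeros of $\sigma(x/(1+y))$, where $\sigma$ is the Weierstrass function, satisfy (\ref{cm}) and collapse to a point at $y=-1$.

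Theorem \ref{t1} is derived from the solution of the Cauchy problem. We state it here for separated particles. The general form, which allows collisions, is Theorem \ref{t3}.

\begin{theo}\label{t2}
Let $x_i,p_i\in\CC$, $i\ge1$, be such that for every $\e>0$
\begin{equation}\label{data}
|p_i|+\sup_{j\ne i}|x_i-x_j|^{-1}\le C_\e(1+|x_i|)^\e .
\end{equation}
Then there is an entire tau-function $T$ of order at most two such that $T(x,0)$ has simple zeros at the points $x_i$ and no other zeros, and the zeros of $T(x,y)$ satisfy (\ref{cm}) with $\dot x_i(0)=-2p_i$.

Let $\tau_\nu$ be the rational tau-function of the first $\nu$ particles. Then on each $\CC^n$
$$
T(t)=\lim_{\nu\to\infty}e^{Q_\nu(t)}\,\tau_\nu(\Lambda_\nu t)
$$
locally uniformly, for some polynomials $Q_\nu$ of degree at most two and some unipotent triangular matrices $\Lambda_\nu$.
\end{theo}

In particular, {\it every} uniformly discrete subset of the plane, with any bounded velocities, is the initial set of poles of a globally meromorphic solution of the KP hierarchy. In general these solutions lie outside the Segal--Wilson class (\cite{sw}); see the remark at the end of Section 3.

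Special solutions of (\ref{cm}), in which the positions determine the velocities, are given by zeros of solutions of the heat equation (see \cite{csv}). For Calogero's ``goldfish'' equations, zeros of entire functions of order less than one were recently considered in \cite{ley}. In both cases the entire function satisfies a linear equation.

The passage from local data to a global tau-function or wave function is the hardest step in \cite{sh86} and \cite{kr}. There it rests on the compactness of the abelian variety. Theorem \ref{t1} shows that the global extension in the times does not need it. We do not reprove the other step of those papers, the identification of the abelian variety with a Jacobian. We also make no claim about solutions of (\ref{rr}) of order three or more.

The main difficulty is that a planar configuration of positive density is critical: the sums $\sum_j|x_i-x_j|^{-2}$ diverge, and the Lax matrices of the finite subsystems admit no uniform spectral bound. We therefore deform the configuration holomorphically, $x_i\to x_i|x_i|^z$. For ${\rm Re}\,z>0$ the sums converge, and the tau-function is entire of order two. For all small $z$ we prove only a rough factorial bound for its Taylor coefficients. The two-constants theorem shows that these two facts together give the good bound at $z=0$. The use of a holomorphic parameter to reach a critical estimate is modeled on the theory of quasiconformal maps (\cite{ast}). The rough bound depends on a freedom in the normalization of the wave function, which comes from the additional symmetries of Orlov and Schulman (\cite{os}).

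In the next section we construct the wave functions and describe this freedom. Section 3 contains the estimates and the proof of Theorem \ref{t2}. In the last section we prove Theorem \ref{t1}.

\section{Normalized wave functions}

We use the following facts of the KP theory (\cite{sato,sw,dickey,eh}). The variable $t_j$ has weight $j$, $t_1=x$, $\p=\p_x$, and $[k^{-1}]=(k^{-1},k^{-2}/2,k^{-3}/3,\ldots)$.

Let $\phi=1+\sum_{s\ge1}\xi_s(x)k^{-s}$, where $\xi_s\in\CC[[x]]$. It is the symbol of the operator $S=1+\sum\xi_s\p^{-s}$. There is a unique formal tau-function with $\tau(0)=1$ such that $\phi(t,k)=\tau(t-[k^{-1}])/\tau(t)$ equals $\phi$ at $t=(x,0,\ldots)$. The operator $S(t)$ with the symbol $\phi(t,k)$ is the unique solution of the equations
\begin{equation}\label{sato}
\p_{t_j}S=B_jS-S\p^j,\qquad B_j \mbox{ a differential operator},
\end{equation}
with the given initial value. Put $f_j(k)=\p_x^j(e^{kx}\phi)|_{x=0}=\sum_{i\ge0}f_{j,i}k^{j-i}$. Then
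\begin{equation}\label{miwa}
\tau(-[k_1^{-1}]-\cdots-[k_m^{-1}])=\det\big(f_{j-1}(k_i)\big)\big/\det\big(k_i^{j-1}\big).
\end{equation}
Equivalently, $\tau=\sum\pi_\l s_\l(t)$, where $s_\l$ are the Schur polynomials and, for the transposed partition $\l'$,
\begin{equation}\label{pl}
\pi_{\l'}=\pm\det\big(f_{j-1,\,\l_i-i+j}\big)_{i,j\le {\rm length}(\l)} .
\end{equation}
In particular, the terms of weight at most $m$ depend only on $\xi_1,\ldots,\xi_m$. In Frobenius notation $\pi_{(a_1\ldots a_r|b_1\ldots b_r)}=\det(\pi_{(a_i|b_j)})$. The function $\chi(t;k,l)=\tau(t-[k^{-1}]+[l^{-1}])/\tau(t)$ satisfies
\begin{gather}
\chi(0;k,l)=1+(k-l)\sum_{a,b\ge0}\pm\,\pi_{(a|b)}\,l^{-a-1}k^{-b-1},\label{hook}\\
\p_x\big(e^{(k-l)x}\chi\big)=(k-l)\,e^{(k-l)x}\phi(t,k)\,\phi^+(t,l),\label{fay}
\end{gather}
where $\phi^+(t,l)=\tau(t+[l^{-1}])/\tau(t)$. Finally, the lowest weight part of any nonzero formal solution of the Hirota equations is a multiple of one Schur polynomial, and $s_\l(x,0,\ldots)\not\equiv0$. Hence for an entire tau-function
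\begin{equation}\label{nv}
T(\cdot,y)\not\equiv0\quad\mbox{for every } y .
\end{equation}

A {\it quadruple} $A=(X,L,v,w)$ consists of two $N\times N$ matrices, a column and a row, such that
\begin{equation}\label{com}
[X,L]=1-vw .
\end{equation}
Wilson (\cite{w}) proved that $GL_N$ acts freely on the quadruples, and that the quotient is a smooth irreducible affine variety ${\cal C}_N$. If $X$ has simple eigenvalues $x_i$, then $A$ is conjugate to a quadruple with
\begin{equation}\label{nf}
X={\rm diag}(x_i),\qquad L_{ii}=p_i,\qquad L_{ij}=-(x_i-x_j)^{-1},\qquad v_i=w_i=1 .
\end{equation}
For every quadruple
$$
\tau_A(t)=\det\Big(-X+\sum_{j\ge1}jt_jL^{j-1}\Big)
$$
is a tau-function. In the case (\ref{nf}) the zeros of $\tau_A(x,y)$ solve the finite system (\ref{cm}) with the velocities $-2p_i$. From (\ref{com}) we get
\begin{equation}\label{phiA}
\phi_A(x,k)=\det\big(1-(x-X)^{-1}(k-L)^{-1}\big)=1-w(x-X)^{-1}(k-L)^{-1}v .
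\end{equation}

Let $A_\a$, $\a\in F$, be a finite family of quadruples such that the spectra of $X_\a$ are disjoint and do not contain $0$. We call them {\it clusters}. They define one quadruple $A=A_F$: we put $X=\oplus X_\a$, $v=(v_\a)$, $w=(w_\a)$, $L_{\a\a}=L_\a$, and find the other blocks from $X_\a L_{\a\b}-L_{\a\b}X_\b=-v_\a w_\b$. Explicitly, for any column $b_\b$,
\begin{equation}\label{glue}
L_{\a\b}b_\b=-g(X_\a)v_\a,\qquad g(x)=w_\b(x-X_\b)^{-1}b_\b .
\end{equation}

We are going to write the wave function as a product over the clusters, with convergence factors as in the Weierstrass product. A {\it rule} $d$ is a collection of integers $d_\a(s)\ge-1$. Let $J_d$ denote the Taylor polynomial of degree $d$ at $x=0$, with $J_{-1}=0$. Define series $\ell_\a=\sum_{s\ge1}\ell_{\a,s}(x)k^{-s}$, $\omega=\sum\omega_sk^{-s}$ and $H_\a=\sum H_{\a,s}k^{-s}$ by
\begin{gather}
\ell_\a=\ln\Big(1-w_\a(x-X_\a)^{-1}\big(k-L_\a+H_\a(X_\a)\big)^{-1}v_\a\Big),\label{r1}\\
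\omega_s=\sum_\a\big(\ell_{\a,s}-J_{d_\a(s)}\ell_{\a,s}\big),\qquad H_\a=\p_x(\omega-\ell_\a).\label{r2}
\end{gather}
The function $\ell_{\a,s}$ depends only on $H_{\a,s'}$ with $s'\le s-2$, so this is a recursion. The function $\ell_{\a,s}$ is rational, vanishes at infinity, and has poles only on the spectrum of $X_\a$. The coefficients of $H_\a$ are holomorphic on that spectrum.

\begin{lem}\label{l21}
If $d\equiv-1$, then $e^\omega=\phi_A$. For any rule $d$ and any series $\tilde k=k+O(k^{-1})$ with constant coefficients,
$$
e^{kx+\omega}=S_A\,G\,e^{\tilde kx},
$$
where $S_A$ has the symbol $\phi_A$, and $G=1+\sum_{s\ge1}G_s(x)\p^{-s}$ has polynomial coefficients.
\end{lem}
{\it Proof.} Call a series $\phi$ in $k^{-1}$ {\it adapted} to $A$ if it can be written as
\begin{equation}\label{ad}
\phi=f+w(x-X)^{-1}b,\qquad f(X)v=(L-k)b,
\end{equation}
where $b$ is independent of $x$ and the coefficients of $f$ are holomorphic near the spectrum of $X$. By (\ref{glue}), a series adapted to every $A_\a$ is adapted to $A$.

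Let $h=O(k^{-1})$ have holomorphic coefficients, $E=e^h$, and $R=(x-X)^{-1}$. Then
$$
E\,(f+wRb)=Ef+f_1+wR\,E(X)b,\qquad f_1=w\big(E(x)-E(X)\big)Rb .
$$
We have $[R,L]=R^2-RvwR$, and the integral of $RvwR$ around the spectrum vanishes. The Cauchy formula therefore gives $f_1(X)v=\big(E'(X)-[E(X),L]\big)b$. Hence
\begin{equation}\label{mult}
f(X)v=\big(L-k-h'(X)\big)b\quad\Longrightarrow\quad e^h(f+wRb)\ \mbox{ is adapted}.
\end{equation}
Take here $A_\a$, $f=1$ and $h=\omega-\ell_\a$. Then (\ref{r1}) says that $e^\omega$ is adapted to each $A_\a$, and so to $A$. Using (\ref{mult}) once more, with $h=(k-\tilde k)x$, we see that $\tilde\phi=e^{(k-\tilde k)x+\omega}$ is adapted to $A$ with the parameter $\tilde k$ in place of $k$.

Consider adapted series whose coefficients are rational with poles only on the spectrum of $X$. In (\ref{ad}) $f$ is then the polynomial part of $\phi$, and $b=(L-k)^{-1}f(X)v$. So such a series is determined by its polynomial part. For $d\equiv-1$ the polynomial part of $e^\omega$ is $1$, and we get (\ref{phiA}).

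If $\phi$ is adapted, then so is $(x+\p_k)\phi$. Indeed, by (\ref{com}) it corresponds to the pair $xf+\p_kf+wb$, $Xb+\p_kb$. Therefore $e^{-kx}S_AGe^{kx}$ is adapted for every $G$ with polynomial coefficients. Its $s$-th coefficient is $G_s$ plus terms which depend on $G_1,\ldots,G_{s-1}$. So we can choose $G$ to give the polynomial part of $\tilde\phi$. The lemma is proved.

\medskip
The rule $d\equiv1$ will be called {\it standard}. We denote by $T_F$ the tau-function of $e^\omega$ for the standard rule. The next lemma shows that a given finite set of flows is not changed by much larger subtractions.

\begin{lem}\label{l22}
On $\CC^n$ we have
\begin{equation}\label{gauge}
T_F(t)=e^{Q(t)}\tau_A(\Lambda t),\qquad(\Lambda t)_j=t_j+\sum_{i\ge j+2}\Lambda_{ji}t_i ,
\end{equation}
where $\deg Q\le2$, and $\Lambda_{ji}$ are universal polynomials in $g_s=-\sum_\a\ell'_{\a,s}(0)$, $s\le n$. Moreover, for every rule such that
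\begin{equation}\label{adm}
1\le d_\a(s)\le\lceil s/4n\rceil ,
\end{equation}
the tau-function $\tau^d$ of $e^\omega$ coincides with $T_F$ on $\CC^n$.
\end{lem}
{\it Proof.} Take a rule satisfying (\ref{adm}), and put $\tilde k=k+\sum_{s\le4n}g_sk^{-s}$. The $s$-th coefficient of $\omega+(k-\tilde k)x$ is bounded at infinity if $s\le4n$. It is $O(|x|^{s/2n})$ if $s>4n$, since then $\lceil s/4n\rceil\le s/2n$. Hence the operator $\tilde S=S_AG$ of Lemma \ref{l21} has the form $1+\sum a_s\p^{-s}$ with rational $a_s=O(|x|^{s/2n})$. Operators of this form make a group, which contains $S_A$. Therefore
$$
G=c(\p)+\sum_{a\ge1,\ s\ge2na}G_{as}\,x^a\p^{-s},
$$
where $c(\p)$ has constant coefficients. Let $G(t)$ be obtained from $G$ by the substitution of $x+\sum_{j=2}^njt_j\p^{j-1}$ for $x$. The term with indices $a,s$ becomes an operator of order at most
$$
a(n-1)-s\le-s/2-a\le-n-1 .
$$
So $G(t)$ is well defined, $G(t)=c(\p)+O(\p^{-n-1})$, and $\p_{t_j}G=[\p^j,G]$ for $j\le n$. It follows that $S_A(t)G(t)$ satisfies (\ref{sato}) for $j\le n$, and so it equals $\tilde S(t)$ on $\CC^n$.

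Let $\tilde\tau$ be the tau-function of $\tilde S$, and $\Psi=\ln(\tilde\tau/\tau_A)$. We have shown that on $\CC^n$
$$
\Psi(t-[k^{-1}])-\Psi(t)=\ln c(k)+O(k^{-n-1}).
$$
By induction on $j$, the derivatives $\p_{t_j}\Psi$, $j\le n$, are constant on $\CC^n$.

It remains to change the spectral parameter. Its effect is known (see \cite{kaz}), and is seen from (\ref{miwa}):
$$
\tau^d\Big(-\sum[k_i^{-1}]\Big)=\tilde\tau\Big(-\sum[\tilde k_i^{-1}]\Big)\prod_{i<j}\frac{\tilde k_i-\tilde k_j}{k_i-k_j}\,.
$$
The logarithm of the product has degree at most two in the variables $t_j=-\sum_ik_i^{-j}/j$, and $\tilde k^{-j}=k^{-j}+O(k^{-j-2})$. This proves (\ref{gauge}) for $\tau^d$.

For $s\le4n$ all the rules (\ref{adm}) are standard. So $\Lambda$, and the terms of $\tau^d$ of weight at most $4n$, do not depend on $d$. The monomials of $Q$ have weight at most $2n$. Hence $Q$ does not depend on $d$ either. The lemma is proved.

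\section{Global existence of the tau-function}

A {\it configuration} is a family of clusters $A_\a$ of sizes $N_\a$, together with centers $c_\a\in\CC$ and radii $r_\a>0$. It is called {\it $K$-bounded} if the spectrum of $X_\a$ lies in the disc $|x-c_\a|\le r_\a$ and
$$
N_\a,\quad\|X_\a-c_\a\|/r_\a,\quad r_\a\|L_\a\|,\quad\|v_\a\|,\quad\|w_\a\|\ \le K .
$$
Put $\rho_\a=|c_\a|$. For real $\sigma$ let $\K(K,\sigma)$ be the class of {\it finite} $K$-bounded configurations such that
\begin{equation}\label{cl}
|c_\a-c_\b|\ge4(r_\a+r_\b)\ \ (\a\ne\b),\qquad\rho_\a\ge\max(1,6r_\a),\qquad K^{-1}\rho_\a^\sigma\le r_\a\le K\rho_\a^{1/2}.
\end{equation}
In the next three lemmas $C$ denotes various constants which depend only on $K,\sigma,n$. They never depend on the number of clusters.

Let $\sum'$ be the sum over those $\a$ for which $|x-c_\a|\ge3r_\a$. Then
\begin{gather}
{\sum}'\,|x-c_\a|^{-2}\le C\qquad(\sigma>0),\label{s1}\\
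{\sum_{\rho_\a\le R}}'\,|x-c_\a|^{-2}\le CR^{3|\sigma|}\qquad(\sigma<0,\ R\ge\max(1,|x|)).\label{s2}
\end{gather}
Indeed, each term is at most the area integral of $C|\zeta|^{-2\sigma}|x-\zeta|^{-2}$ over the disc $|\zeta-c_\a|\le r_\a$. These discs are disjoint, and on them $|\zeta|\ge5/6$ and $|x-\zeta|\ge2\rho_\a^\sigma/K$. For $\sigma>0$ the total integral is bounded. In the second case it is $O(R^{2|\sigma|}\ln 2R)$.

We use majorant series in $u=k^{-1}$. The notation $f\ll g$ means that the norm of each coefficient of $f$ is at most the corresponding coefficient of $g$.

\begin{lem}\label{l31}
Suppose that $H_\a(x)\ll h(u)$ for $|x-c_\a|\le2r_\a$. Then for $|x-c_\a|>2r_\a$
$$
\ell_{\a,s}(x)=\int\frac{d\mu_{\a,s}(\zeta)}{x-\zeta}\,,\qquad
\sum_s\|\mu_{\a,s}\|\,u^s\ll\frac{Cu}{1-Cu\,(r_\a^{-1}+h(u))}\,,
$$
where $\mu_{\a,s}$ are measures on the circle $|\zeta-c_\a|=2r_\a$.
\end{lem}
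{\it Proof.} We omit $\a$. Cramer's rule gives $\|(x-X)^{-1}\|\le C/|x-c|$ for $|x-c|\ge2r$. By the Cauchy formula $H(X)\ll Ch$, and so
$$
(k-L+H(X))^{-1}\ll B:=u/\big(1-Cu(r^{-1}+h)\big).
$$
Expanding the logarithm in (\ref{r1}) we get $\ell\ll C|x-c|^{-1}B/(1-CB/r)$ for $|x-c|\ge 2r$. The series $B/(1-CB/r)$ has the same form as $B$, with a larger constant. It remains to take $d\mu_s=\ell_s\,d\zeta/2\pi i$.

\medskip
We first consider the configurations whose density decays at infinity.

\begin{lem}\label{l32}
If $\sigma>0$ and $F\in\K(K,\sigma)$, then $|T_F(t)|\le Ce^{C|t|^2}$ on $\CC^n$.
\end{lem}
{\it Proof.} Take either the rule $d\equiv-1$ or the standard rule. Let $h_s$ be the maximum of $|H_{\b,s}(x)|$ over all $\b$ and $|x-c_\b|\le2r_\b$. Lemma \ref{l31}, together with (\ref{s1}) at $x=c_\b$ and $x=0$, gives
$$
h\ll\frac{Cu}{1-Cu(1+h)}\,,\qquad h=\sum h_su^s .
$$
By induction $h$ is majorized by the solution of the corresponding equation, which is holomorphic at $u=0$. So $\|\mu_{\a,s}\|\le C^s$. For the standard rule we conclude that the matrix $\Lambda$ in (\ref{gauge}) is bounded by $C$. By (\ref{pl}), so are the coefficients of $T_F$ of weight at most $2n$.

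Now let $d\equiv-1$, so that $e^\omega=\phi_A$. There is $\kappa\ge30$, depending only on $K,\sigma$, such that for $|k|\ge\kappa/2$ the series $\omega$ converges and
\begin{equation}\label{lip}
|\p_x\ln\phi_A(x,k)|\le1\quad\mbox{outside the discs }|x-c_\a|<3r_\a .
\end{equation}
The coefficient of $x^{-1}$ in $\omega$ at infinity is $-w(k-L)^{-1}v=-\tr(k-L)^{-1}$. This series converges as well, so the spectrum of $L$ lies in $|k|<\kappa$. The function $\phi_A^+(x,-k)$ is the function (\ref{phiA}) for the clusters $(X_\a^T,-L_\a^T,w_\a^T,v_\a^T)$. So it also satisfies (\ref{lip}). Thus
$$
\hat\chi(k,l)=\frac{\chi_A(0;k,l)}{\phi_A(0,k)\,\phi_A^+(0,l)}
$$
is holomorphic in $k^{-1},l^{-1}$ for $|k|,|l|\ge\kappa$, and $\hat\chi(\infty,\infty)=1$.

Let $|k|=\kappa$ and $|l|=2\kappa$. Take the ray on which $(k-l)x\le0$, and replace each of its chords in a disc $|x-c_\a|\le3r_\a$ by the shorter arc. Since $3r_\a\le\rho_\a/2$, on this path ${\rm Re}\,(k-l)x\le-\kappa|x|/2$, and the length $s$ of the path from $0$ to $x$ is at most $5|x|$. The function $\chi_A$ is rational in $x$. Integrating (\ref{fay}) along the path and using (\ref{lip}) we get
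$$
|\hat\chi(k,l)|\le3\kappa\int_0^\infty e^{2s-\kappa s/10}\,ds\le3\kappa .
$$
By the maximum principle the same bound holds for $|k|\ge\kappa$, $|l|\ge2\kappa$. Hence $|\hat\chi-1|\le1/2$ for $|k|,|l|\ge C$.

Multiply $\tau_A$ by the exponent of a formal affine function of $t$ so that the new tau-function $\tau^0$ has $\tau^0(0)=1$ and $\phi^0(0,k)=1$. Since $\chi_A(0;l,l)=1$, we have $\chi^0(0;k,l)=\hat\chi(k,l)/\hat\chi(l,l)$. By (\ref{hook}) the coefficients of $\tau^0$ satisfy $|\pi_{(a|b)}|\le C^{a+b+1}$. A general coefficient $\pi_\l$ is a determinant of size at most $|\l|^{1/2}$ formed from these. So $|\pi_\l|\le C^{|\l|}$. The Cauchy identity $\sum|s_\l(t)|^2=\exp\sum j|t_j|^2$ now gives
\begin{equation}\label{cs}
|\tau^0(t)|^2\le\sum_\l4^{-|\l|}\cdot\exp\sum_{j\le n}j(2C)^{2j}|t_j|^2,\qquad t\in\CC^n .
\end{equation}
Finally, $T_F(t)=e^{Q(t)}\tau^0(\Lambda t)$ with $\deg Q\le2$. The coefficients of $Q$ are bounded by $C$, because $\Lambda$ and the second order jets of $\ln T_F$ and $\ln\tau^0$ at $0$ are bounded. The lemma is proved.

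\medskip
If the density grows at infinity, the same argument fails. In this case we use Lemma \ref{l22}, and choose a separate rule for each Taylor coefficient.

\begin{lem}\label{l33}
If $F\in\K(K,-1/16n)$, then the coefficient in $T_F$ of any monomial in $t_1,\ldots,t_n$ of weight $m\ge1$ is at most $(Cm)^{Cm}$ in absolute value.
\end{lem}
{\it Proof.} Put $\delta=1/4n$ and $R_\a=\max(\rho_\a,m^2)$. Let $d_\a(s)=\lceil\delta s\rceil$ if $\rho_\a\ge m^2$, and $d_\a(s)=1$ otherwise. This rule satisfies (\ref{adm}), so it may be used to compute $T_F$ on $\CC^n$. For $s\le m$ let $b_s$ be the least number such that
$$
\|\mu_{\a,s}\|\le b_sR_\a^{\gamma}\quad\mbox{for all }\a,\qquad\gamma=\delta(s-1).
$$

Let $|x-c_\b|\le2r_\b$. We also allow an extra index $\b=0$, for which $|x|\le1/2$, $c_0=0$ and $R_0=m^2$. Let $\a\ne\b$, $|\zeta-c_\a|=2r_\a$ and $q=|x/\zeta|$. The contribution of the cluster $\a$ to $\omega_s'(x)$ is the integral with respect to $\mu_{\a,s}$ of the kernel
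$$
M_d=\p_x\,\frac{(x/\zeta)^{d+1}}{x-\zeta}\,,\qquad d=d_\a(s).
$$
We have $|M_d|\le(d+2)q^d(1+q)|x-\zeta|^{-2}$ and $1+q\le2+|x-\zeta|/|\zeta|$. Therefore
\begin{equation}\label{ker}
|M_d|\le Cd\,\frac{q^d}{1+q}\,E_{\a\b},\qquad E_{\a\b}=|c_\a-c_\b|^{-2}+\rho_\a^{-2}.
\end{equation}
We claim that
\begin{equation}\label{ker2}
R_\a^\gamma\,|M_d|\le Cm\,R_\b^\gamma\,\min\big(1,(R_\b/R_\a)^\delta\big)\,E_{\a\b}.
\end{equation}
If $\rho_\a<m^2$, this is clear, since $d=1$ and $R_\a\le R_\b$. Let $\rho_\a\ge m^2$. Then $d-1\le\gamma\le d-\delta$, so $q^d/(1+q)\le q^\gamma\min(1,q^\delta)$. By (\ref{cl}) every radius satisfies $r_\a\le KR_\a/m$, and hence $q\le(1+C/m)R_\b/R_\a$. Since $\gamma+\delta\le m$, the factor $1+C/m$ contributes only a constant. This proves (\ref{ker2}).

The cluster $\b$ itself contributes to $H_{\b,s}$ only through its Taylor polynomial. The corresponding kernel is at most $\sum_{a=1}^daq^{a-1}|\zeta|^{-2}\le Cm^2$, because either $d=1$ or $q\le1+C/m$.

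We sum (\ref{ker2}) over dyadic annuli. By (\ref{s2}), where $3|\sigma|=3\delta/4$,
$$
\sum_{\a\ne\b}\min\big(1,(R_\b/R_\a)^\delta\big)E_{\a\b}\le C\sum_{j\ge0}2^{-j\delta}(2^jR_\b)^{3\delta/4}\le CR_\b^\delta .
$$
Thus, for $s\le m$,
\begin{equation}\label{hb}
|H_{\b,s}|\le Cm^2b_sR_\b^{\delta s}\ \ (|x-c_\b|\le2r_\b),\qquad
|\omega_s'|\le Cm^2b_s\,m^{2\delta s}\ \ (|x|\le1/2).
\end{equation}
Insert the first bound and $r_\b^{-1}\le KR_\b^\delta$ in Lemma \ref{l31}, and replace $R_\b^\delta u$ by $u$. For $b=\sum b_su^s$ we get
$$
b\ll\frac{Cu}{1-Cu(1+m^2b)}\pmod{u^{m+1}}.
$$
The series $m\,b(u/m)$ then satisfies the majorant inequality of Lemma \ref{l32}. Hence $b_s\le(Cm)^s$.

Since $\omega_s(0)=0$, the second bound in (\ref{hb}) gives $|\omega_s|\le(Cm)^{Cs}$ for $|x|\le1/2$, $s\le m$. The same holds for the coefficients $\xi_s$ of $e^\omega$. By the Cauchy estimates,
$$
|f_{j,i}|=\Big|\sum_a\binom ja\,\xi_{i-a}^{(a)}(0)\Big|\le(Cm)^{Ci},\qquad i,j\le m .
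$$
So (\ref{pl}) gives $|\pi_\l|\le m!\,(Cm)^{Cm}$ for $|\l|=m$. There are at most $2^m$ such partitions, and the coefficients of $s_\l$ are at most $m!$ in absolute value. The lemma is proved.

\medskip
We call a finite or countable $K$-bounded configuration {\it tempered} if for every $\e>0$
\begin{equation}\label{temp}
|c_\a-c_\b|\ge8(r_\a+r_\b)\ \ (\a\ne\b),\qquad K_\e^{-1}(1+\rho_\a)^{-\e}\le r_\a\le K .
\end{equation}
It is {\it centered} if in addition $\rho_\a\ge\max(1,6r_\a)$. The centers of a tempered configuration have no finite limit point. So it becomes centered after we move the origin to a point $a$ with $|a-c_\a|\ge6r_\a$ for all $\a$, and make a dilation. Any point of a circle $|a-c_\b|=6r_\b$ will do. Translations of $t_1$ and dilations $t_j\to\l^jt_j$ preserve the KP hierarchy and the form of (\ref{gauge}).

\begin{theo}\label{t3}
Let a centered tempered configuration be exhausted by finite subfamilies $F$. Then $T_F$ converges, locally uniformly on each $\CC^n$, to an entire tau-function $T$ with $T(0)=1$. For every $\e>0$
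$$
|T(t)|\le C\exp|t|^{2+\e},\qquad t\in\CC^n,
$$
where $C$ depends only on $n$, $\e$ and the constants of the configuration.
\end{theo}
{\it Proof.} For $|z|\le z_0=1/48n$ put $\l_\a=\rho_\a^{\,z}$. Let $F(z)$ be the configuration with the clusters $(\l_\a X_\a,\l_\a^{-1}L_\a,v_\a,w_\a)$, the centers $\l_\a c_\a$ and the radii $|\l_\a|r_\a$. It is $K$-bounded. Let us check (\ref{cl}).

Suppose that $\rho_\a\le\rho_\b$, and put $\ell=|c_\a-c_\b|$, $e^a=\rho_\b/\rho_\a$. Then
$$
\rho_\a\,|\l_\a/\l_\b-1|\le\rho_\a(e^{|z|a}-1)\le|z|(\rho_\b-\rho_\a)\le\ell/4 .
$$
So the new distance between the centers is at least $\frac34|\l_\b|\ell$. As $r_\a\le\rho_\a/6$, the sum of the new radii is at most $(\frac18+\frac1{24})|\l_\b|\ell$. This gives the first inequality in (\ref{cl}). The second one is clear. The new values of $\rho_\a$ and $r_\a$ are $\rho_\a^{1+{\rm Re}\,z}$ and $r_\a\rho_\a^{{\rm Re}\,z}$. Hence (\ref{temp}) implies
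$$
F(z)\in\K(K',-1/16n)\ \mbox{ for all } z,\qquad F(z)\in\K(K'_\eta,\eta/3)\ \mbox{ for }{\rm Re}\,z\ge\eta>0,
$$
with constants independent of $F$ and $z$.

Let $\varphi(z)$ be the coefficient in $T_{F(z)}$ of a monomial in $t_1,\ldots,t_n$ of degree $D\ge1$. By (\ref{r1}), (\ref{r2}) and (\ref{pl}) it is holomorphic in $z$. The weight of the monomial is at most $nD$, so by Lemma \ref{l33}
$$
|\varphi(z)|\le(C_0D)^{C_0D},\qquad|z|\le z_0 .
$$
Lemma \ref{l32} and the Cauchy estimate on the polydisc of radius $\sqrt D$ give
$$
|\varphi(z)|\le C_\eta^D\,D^{-D/2},\qquad|z|\le z_0,\ \ {\rm Re}\,z=\eta .
$$
Let $\vartheta$ be the harmonic measure at $z=0$ of the chord ${\rm Re}\,z=\eta$ in the domain $\{|z|<z_0,\ {\rm Re}\,z<\eta\}$. The function $\ln|\varphi|$ is subharmonic. Therefore, with a new constant $C_\eta$,
$$
|\varphi(0)|\le C_\eta^D\,D^{-\left(\vartheta/2-C_0(1-\vartheta)\right)D}.
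$$
Here $C_0$ does not depend on $\eta$, and $\vartheta\to1$ as $\eta\to0$. So the exponent can be made arbitrarily close to $-D/2$. Summing the Taylor series we get $|T_F(t)|\le C\exp|t|^{2+\e}$, uniformly in $F$.

It remains to show that the Taylor coefficients converge. We use the standard rule and prove two statements by induction on $s$: the bound $\|\mu_{\a,s}\|\le C_{s,\e}\rho_\a^\e$ holds for every $\e>0$ uniformly in $F$, and each $\ell_{\a,s}$ has a limit. By (\ref{ker}), $|M_1|\le C\min(1,\rho_\b/\rho_\a)E_{\a\b}$, where $\rho_0=1$. Inequality (\ref{s2}) now holds with arbitrarily small $|\sigma|$. So for small $\e$
$$
\sum_{\a\ne\b}\rho_\a^\e\min(1,\rho_\b/\rho_\a)E_{\a\b}\le C_\e\rho_\b^{2\e}.
$$
If the two statements hold for $s$, then $H_{\b,s}=O(\rho_\b^{2\e})$, and $H_{\b,s}$ has a limit by dominated convergence. So does $\omega_s$ for $|x|\le1/2$. Formula (\ref{r1}) and Lemma \ref{l31} give the induction step. By (\ref{pl}) all the Taylor coefficients of $T_F$ converge. The uniform bound makes the convergence locally uniform, and the Hirota equations pass to the limit. The theorem is proved.

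\medskip
To obtain Theorem \ref{t2}, take the clusters $(x_i,p_i,1,1)$ with
$$
c_i=x_i,\qquad r_i=\min\big(1,\ |p_i|^{-1},\ \inf_{j\ne i}|x_i-x_j|/16\big).
$$
By (\ref{data}) this configuration is tempered. Theorem \ref{t3} and (\ref{gauge}) give $T$ and the limit formula. On $\CC^2$ the matrix $\Lambda$ is the identity. By Hurwitz's theorem $T(x,0)$ has exactly the simple zeros $x_i$, and the velocities $-\p_yT/\p_xT$ at these points are $-2p_i$. For any entire tau-function the first Hirota equation reads
\begin{equation}\label{hir}
3\big(\p_y^2\ln T+2(\p_x^2\ln T)^2\big)=\p_x\big(4\p_{t_3}\ln T-\p_x^3\ln T\big).
\end{equation}
It implies (\ref{rr}), and so (\ref{cm}). Theorem \ref{t2} is proved.

\medskip
\noindent{\it Remark.} Let $x_i$ be the points of the square lattice in an open quadrant. The sums $\sum_{|x_i|<R}x_i^{-2}$ are unbounded. By Lindel\"of's theorem $T(x,0)$ has order two and infinite type. So the order in Theorem \ref{t2} is sharp. The Segal--Wilson tau-functions of the big cell satisfy $|\pi_\l|\le C^{|\l|}$, and by (\ref{cs}) they have finite type. Hence this solution is not in their class.

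\section{The Calogero--Moser flow}

In this section we prove Theorem \ref{t1}. The zeros of a function of bounded type can be arbitrarily close to each other, and their velocities can be arbitrarily large. We show that equation (\ref{cm}) nevertheless makes them a $K$-bounded configuration. In the three lemmas below $\tau$ satisfies the assumptions of Theorem \ref{t1} and condition (a).

\begin{lem}\label{l41}
There are $r_*,\delta_0>0$ and discs $|x-c_\a|<r_\a$, with $r_*\le r_\a\le1$ and $|c_\a-c_\b|\ge8(r_\a+r_\b)$, which contain all the zeros of $\tau(\cdot,y)$ for $|y|<\delta_0$.
\end{lem}
{\it Proof.} Start with the discs of radius $r_*=34^{-2N}$ around the distinct zeros of $\tau(\cdot,0)$. If two discs satisfy $|c-c'|<16(r+r')$, replace them by the disc with center $c$ and radius $17(r+r')$, which contains both. Always take such a pair nearest to the origin. A disc made from $j$ initial discs has radius at most $34^{j-1}r_*$. The first disc with $j>N$ would have $j\le2N$ and radius less than $1$, contrary to (B2). So always $j\le N$, and the process stabilizes on each bounded set. Now double the radii and apply (B3) with $\eta=r_*/2$.

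\medskip
Let $P_\a(x,y)$ be the monic polynomial in $x$ whose roots are the zeros in the disc $\a$. It is holomorphic in $y$ and has constant degree $N_\a\le N$. Its discriminant is not identically zero, because there are no multiple components. The functions
$$
\Phi_\a(x,y)=\sum_{\b\ne\a}\p_x^3\ln P_\b(x,y)
$$
are holomorphic and bounded, uniformly in $\a$, for $|x-c_\a|\le4r_\a$ and $|y|<\delta_0$. Equation (\ref{cm}) for the roots of $P_\a$ is
\begin{equation}\label{loc}
\ddot x_i=-8\sum_{j\ne i}(x_i-x_j)^{-3}-4\Phi_\a(x_i,y),
\end{equation}
where the sum is now over the roots of $P_\a$. When these roots are simple, let $A_\a(y)$ be the quadruple (\ref{nf}) with $p_i=-\dot x_i/2$. Outside a countable set of values of $y$ all the zeros of $\tau$ are simple. Fix such a value $y_0$ with $|y_0|<\delta_0/2$.

\begin{lem}\label{l42}
After a conjugation of each cluster, the configuration $A_\a(y_0)$ is $K$-bounded for some $K$.
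\end{lem}
{\it Proof.} We omit $\a$ and assume $c=0$. As in \cite{kks}, consider the matrix equations
\begin{equation}\label{mat}
\dot X=-2L,\qquad\dot L=2\Phi(X,y),\qquad\dot v=\dot w=0 .
\end{equation}
They preserve (\ref{com}). In a basis in which the quadruple has the form (\ref{nf}) at a given moment, the perturbation formulas for simple eigenvalues give
$$
\dot x_i=-2p_i,\qquad\ddot x_i=\ddot X_{ii}+2\sum_{j\ne i}\frac{\dot X_{ij}\dot X_{ji}}{x_i-x_j}\,.
$$
This is (\ref{loc}). So near any moment at which the roots are simple, $A(y)$ is conjugate to a solution of (\ref{mat}). Division by $P$ gives $\Phi(X,y)=\sum_{j<N_\a}\Phi_j(y)X^j$, where the functions $\Phi_j$ are holomorphic and uniformly bounded for $|y|<\delta_0$.

Put $I_{a,b}=wX^aL^bv$. For any words $W,W'$ in $X,L$ we have
\begin{gather*}
wW[X,L]W'v=wWW'v-(wWv)(wW'v),\\
\tr W[X,L]W'=\tr WW'-wW'Wv .
\end{gather*}
Let $W$ contain $a$ letters $X$ and $b$ letters $L$. By the first identity $wWv-I_{a,b}$ is a universal polynomial in the $I_{a',b'}$ with $b'<b$. Hence (\ref{mat}) implies
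$$
\dot I_{a+1,b}=-2(a+1)I_{a,b+1}+\big(\mbox{a universal polynomial in }\Phi_j\mbox{ and }I_{a',b'},\ b'\le b\big).
$$
The functions $I_{a,0}=\tr X^a$ are holomorphic and uniformly bounded. By induction on $b$, each $I_{a,b}$ extends holomorphically to $|y|<\delta_0$ and is bounded on compact subsets, uniformly in $\a$.

The traces of words are also polynomials in the $I_{a,b}$. Indeed, by the second identity and induction on the length, this is true for the difference of the traces of two words with the same letters. It is true for the sum over all such words, since $\tr(sX+L)^j=w(sX+L)^jv$ by (\ref{com}). The functions $\tr W$ and $wWv$ generate the ring of invariants. So the points $A_\a(y_0)$ lie in a fixed compact subset of $\bigcup_{j\le N}{\cal C}_j$. The projection of the quadruples onto ${\cal C}_j$ is a principal bundle, so this subset is the image of a compact set of quadruples. Since $r_*\le r_\a\le1$, the lemma is proved.

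\medskip
The configuration $A_\a(y_0)$ is therefore tempered. We center it, apply Theorem \ref{t3}, return to the original coordinate, and shift $t_2$ by $y_0$. The result is an entire tau-function $T$ of order at most two, and by (\ref{gauge})
\begin{equation}\label{lim}
T(x,y)=\lim_F e^{Q_F(x,y)}\,\tau_{A_F}(x,y-y_0),\qquad\deg Q_F\le2 .
\end{equation}

\begin{lem}\label{l43}
The functions $\tau$ and $T$ are related by (\ref{ga}).
\end{lem}
{\it Proof.} For a set $F$ of indices consider the system
\begin{equation}\label{sys}
\dot X_\a=-2L_\a,\qquad\dot L_\a=2\sum_{\b\in F,\ \b\ne\a}\big(\p_x^3\ln\det(x-X_\b)\big)\big|_{x=X_\a},\qquad\a\in F,
\end{equation}
with the initial data of Lemma \ref{l42} at $y_0$. As long as all the matrices stay within a fixed small distance of their initial values, the spectra stay in the discs $|x-c_\a|\le3r_\a/2$. The term with the index $\b$ is then $O(|c_\a-c_\b|^{-3})$, and the right hand sides are bounded uniformly in $\a$ and $F$. Hence for finite $F$ the solution exists, and stays in this neighborhood, in a disc $|y-y_0|<\delta_1$ independent of $F$. Its eigenvalues satisfy the finite system (\ref{cm}) near $y_0$. So
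$$
\prod_{\a\in F}\det(x-X_\a(y))=\tau_{A_F}(x,y-y_0).
$$

For the same reason the solutions of (\ref{mat}) with the given functions $\Phi_\a$ exist in a common disc, which we may take to be the same. Their characteristic polynomials are $P_\a$. So they solve (\ref{sys}) for the set of all indices.

As $F$ increases, the $j$-th Taylor coefficients at $y_0$ of the finite solutions converge to those of the infinite one. This follows from (\ref{sys}) by induction on $j$ and dominated convergence. The solutions are uniformly bounded, so they converge locally uniformly in $y$. Hence, for $x$ outside the discs $|x-c_\a|\le2r_\a$,
$$
\lim_F\p_x^3\ln\tau_{A_F}(x,y-y_0)=\sum_\a\p_x^3\ln P_\a=\p_x^3\ln\tau ,
$$
where the last equality follows from (B1). By (\ref{lim}) and analytic continuation, $\p_x^3\ln(\tau/T)=0$ on $\CC\times\Delta$. By (B1) and (\ref{nv}), neither divisor contains a line $y={\rm const}$. So the two divisors coincide, and $\ln(\tau/T)$ is holomorphic and quadratic in $x$. The lemma is proved.

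\medskip
We have shown that (a) implies (b). Let us derive (c). By (\ref{lim}) it is enough to approximate each $\tau_A(x,y)$ by Jacobian functions. Since ${\cal C}_N$ is irreducible, we may assume that $L={\rm diag}(k_i)$ with distinct $k_i$, and that $X_{ij}=(k_i-k_j)^{-1}$ for $i\ne j$. Then
$$
\tau_A(x,y)=\lim_{\e\to0}\det\left(\frac{\delta_{ij}}\e\,e^{\e(x-X_{ii})+((k_i+\e)^2-k_i^2)y}-\frac1{k_i+\e-k_j}\right).
$$
The determinant on the right is the soliton tau-function of the rational curve with the nodes $k_i\sim k_i+\e$. It is a limit of the Jacobian functions of smooth curves degenerating to this curve (\cite{mum}, Chapter IIIb, \S5). So (a) implies (c).

Conversely, by (\ref{hir}) entire tau-functions satisfy (\ref{rr}), and so do Jacobian functions. Equation (\ref{rr}) states that certain contour integrals vanish. It is preserved by locally uniform limits and by the factor in (\ref{ga}). So each of (b) and (c) implies (a).

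It remains to prove that the bounded type is preserved. Each closed disc of radius $6$ contains a point $a$ with $|a-c_\a|\ge6r_\a$ for all $\a$. We can center the configuration at any such point, always with the same dilation. Since $r_*\le r_\a\le1$, the constants in Theorem \ref{t3} do not depend on $a$. Undoing the dilation, we get entire tau-functions $T_a$ with $T_a(0)=1$ which are locally bounded on each $\CC^n$, uniformly in $a$. By Lemma \ref{l43} and analytic continuation, $T_a(x,y)$ and $T(a+x,y_0+y)$ have the same third logarithmic derivative in $x$. So they have the same zeros.

Every sequence of the functions $T_a$ has a subsequence which converges to an entire tau-function. By (\ref{nv}) the limit does not vanish identically on the line $y=y_1-y_0$. Suppose that (B2) or (B3) fails for $T(x,y_1+y)$. Take a sequence of unit discs, or of zeros, which shows this, and choose the points $a$ within distance $6$ of them. Passing to a convergent subsequence we get a contradiction with Hurwitz's theorem. Condition (B1) follows from (\ref{nv}) and the bound on the order. Theorem \ref{t1} is proved.

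\begin{thebibliography}{99}
\bibitem{amm} H. Airault, H. McKean, J. Moser, Rational and elliptic solutions of the Korteweg--de Vries equation and a related many-body problem, Comm. Pure Appl. Math. 30 (1977), 95--148.
\bibitem{ast} K. Astala, Area distortion of quasiconformal mappings, Acta Math. 173 (1994), 37--60.
\bibitem{csv} G. Csordas, W. Smith, R. Varga, Lehmer pairs of zeros, the de Bruijn--Newman constant $\Lambda$, and the Riemann hypothesis, Constr. Approx. 10 (1994), 107--129.
\bibitem{dickey} L. Dickey, Soliton equations and Hamiltonian systems, 2nd ed., World Scientific, 2003.
\bibitem{eh} V. Enolski, J. Harnad, Schur function expansions of KP tau functions associated to algebraic curves, arXiv:1012.3152.
\bibitem{kaz} M. Kazarian, KP hierarchy for Hodge integrals, Adv. Math. 221 (2009), 1--21.
\bibitem{kks} D. Kazhdan, B. Kostant, S. Sternberg, Hamiltonian group actions and dynamical systems of Calogero type, Comm. Pure Appl. Math. 31 (1978), 481--507.
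\bibitem{kr78} I. Krichever, Rational solutions of the Kadomtsev--Petviashvili equation and integrable systems of $N$ particles on a line, Funct. Anal. Appl. 12 (1978), 59--61.
\bibitem{kr80} I. Krichever, Elliptic solutions of the Kadomtsev--Petviashvili equation and integrable systems of particles, Funct. Anal. Appl. 14 (1980), 282--290.
\bibitem{kr} I. Krichever, Integrable linear equations and the Riemann--Schottky problem, in: Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006, 497--514.
\bibitem{icm} I. Krichever, Abelian pole systems and Riemann--Schottky-type problems, Proc. Int. Cong. Math. 2022, Vol. 2, 1122--1153.
\bibitem{ks} I. Krichever, T. Shiota, Abelian solutions of the KP equation, Amer. Math. Soc. Transl. Ser. 2, 224 (2008), 173--191.
\bibitem{ley} F. Leyvraz, ``Goldfish'' equations for infinitely many particles, arXiv:2607.15237.
\bibitem{mum} D. Mumford, Tata lectures on theta II, Birkh\"auser, 1984.
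\bibitem{os} A. Orlov, E. Schulman, Additional symmetries for integrable equations and conformal algebra representation, Lett. Math. Phys. 12 (1986), 171--179.
\bibitem{pz} V. Prokofev, A. Zabrodin, Elliptic solutions to the KP hierarchy and elliptic Calogero--Moser model, arXiv:2102.03784.
\bibitem{sato} M. Sato, Y. Sato, Soliton equations as dynamical systems on infinite dimensional Grassmann manifold, North-Holland Math. Stud. 81 (1983), 259--271.
\bibitem{sw} G. Segal, G. Wilson, Loop groups and equations of KdV type, Publ. Math. IH\'ES 61 (1985), 5--65.
\bibitem{sh86} T. Shiota, Characterization of Jacobian varieties in terms of soliton equations, Invent. Math. 83 (1986), 333--382.
\bibitem{sh94} T. Shiota, Calogero--Moser hierarchy and KP hierarchy, J. Math. Phys. 35 (1994), 5844--5849.
\bibitem{w} G. Wilson, Collisions of Calogero--Moser particles and an adelic Grassmannian, Invent. Math. 133 (1998), 1--41.
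\end{thebibliography}

\end{document}
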